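\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eproof}{\hfill$\Box$\par\medskip}

\title{Unique continuation property for kinetic Fokker--Planck equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that unique continuation from open sets of phase space holds for the kinetic Fokker--Planck equation with arbitrary bounded time independent lower order terms if and only if the space dimension is one. In dimension one, Gevrey dependence on time of order less than $4/3$ is allowed, but $C^\infty$ dependence is not. Uniqueness follows from two Carleman estimates. The counterexamples are real, smooth and compactly supported in phase space, and are built by means of a subelliptic estimate.
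\end{abstract}

\section{Introduction}\label{sec1}

We study the unique continuation property (UCP) of the kinetic Fokker--Planck equation with non-analytic coefficients. Let $I$ be an open interval, $X\subset\R^d$ a domain and $\omega\subset X\times\R^d$ a nonempty open set. Given a constant $\kappa\ge0$ and bounded coefficients $b,c$, consider
\begin{equation}\label{1.1}
\begin{cases}
(\partial_t+v\cdot\nabla_x-\Delta_v+\kappa|v|^2+b\cdot\nabla_v+c)u=0&\text{in } I\times X\times\R^d,\\
u=0&\text{in } I\times\omega .
\end{cases}
\end{equation}
The question is whether $u$ must vanish identically.

For $\kappa=0$, $b=0$, $c=0$ this is Kolmogorov's equation for the position and velocity of a randomly accelerated particle. For $\kappa=1/4$, $b=-\nabla V(x)$, $c=-d/2$ it is the Kramers equation of Brownian motion in a potential $V$ (see \cite{HN}). It is the basic example of an evolution equation which is hypoelliptic without being parabolic \cite{H67}. By duality, UCP amounts to approximate controllability by a source acting in $\omega$.

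Our purpose is to decide whether the classical UCP for parabolic equations with bounded lower order terms (\cite{Mi}, \cite{SS}) extends to \eqref{1.1}. For analytic coefficients, Holmgren's theorem carries zeros along the velocity directions (see \cite{Bony}). For the Kolmogorov equation, observability and null controllability were obtained in \cite{BZ}, \cite{LM}, \cite{Zh}. They were extended to hypoelliptic Ornstein--Uhlenbeck and quadratic operators in \cite{BP}, where the general problem of how much of the parabolic theory survives for hypoelliptic equations is emphasized. Backward uniqueness was proved in \cite{WZ} for coefficients independent of $x$. These proofs rely on Fourier analysis or on the quadratic structure. The obstacle to a direct Carleman estimate is the commutator $[\Delta_v,v\cdot\nabla_x]=2\nabla_v\cdot\nabla_x$, which has no sign. On the negative side, there are local counterexamples with smooth complex potentials across surfaces which violate pseudoconvexity (\cite{Al}, \cite{AB}) and for some sums of squares of vector fields (\cite{Ba}, see also \cite{LL}). As far as we know, the question for \eqref{1.1} was open in every dimension, even for a real potential $c\in C_0^\infty(\R^{2d})$.

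The answer turns out to depend on the dimension. For the counterexamples we conjugate the operator by a weight which vanishes at the boundary of a small domain, and find at every point a characteristic covector with negative Poisson bracket. H\"ormander's construction (\cite[Section 6.1]{H63}, see also \cite{Zw}) then gives approximate solutions. As in \cite{AB}, the perturbation is obtained by dividing the error by the solution. To keep it real, we first remove the error near the nodal set, using a subelliptic estimate. For uniqueness we propagate zeros first in $v$ and then in $x$. The second step uses only large velocities, and its weight is modeled on the one of Escauriaza, Seregin and \v Sver\'ak \cite{ESS} for backward uniqueness in a half space. The idea that regularity in time can make up for a lack of pseudoconvexity is taken from \cite{Ta} and, for Gevrey classes, from \cite{FLL}.

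We state the counterexamples for a general operator of Kolmogorov type on $\R^m_x\times\R^d_v$, $m,d\ge1$,
$$
L=F(x,v)\cdot\nabla_x-\sum_{i,l=1}^d a_{il}(x,v)\partial_{v_i}\partial_{v_l}+b(x,v)\cdot\nabla_v+c(x,v).
$$
Its coefficients are real and smooth near the origin, and $a=(a_{il})$ is symmetric and positive definite. With $A=\partial_xF(0)$ and $B=\partial_vF(0)$ we assume
\begin{equation}\label{1.2}
F(0)=0,\qquad \operatorname{rank}(B,AB,\dots,A^{m-1}B)=m .
\end{equation}
In \eqref{1.1} we have $F=v$, so \eqref{1.2} holds and $\operatorname{rank}B=d$. Put $\T=\R/\mathbb Z$. In the expression $q\cdot\nabla_v^ju$, the coefficient $q$ is a scalar, a vector or a symmetric matrix according as $j=0,1,2$.

\begin{theorem}\label{thm1}
Assume \eqref{1.2}. Let $\mathcal O$ be an open neighborhood of the origin and $j\in\{0,1,2\}$. For all sufficiently large $\mu$ the following hold.

{\rm (i)} If $\operatorname{rank}B\ge2$, there are real $u,q\in C_0^\infty(\mathcal O)$ with $u\not\equiv0$ and
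$$Lu+q\cdot\nabla_v^ju=\mu u .$$

{\rm (ii)} For any rank of $B$, there are real $u,q\in C_0^\infty(\T\times\mathcal O)$ with $u\not\equiv0$ and
$$\partial_tu+Lu+q\cdot\nabla_v^ju=\mu u .$$
In both cases $\|q\|_{C^N}=O(\mu^{-N})$ as $\mu\to\infty$, for every $N$.
\end{theorem}

Thus $e^{-\mu t}u$ solves the perturbed evolution equation and never leaves $\mathcal O$. The perturbation is arbitrarily small, and may be put in the potential, in the force or in the diffusion matrix. For \eqref{1.1}, the case which remains is $d=1$ with better than $C^\infty$ dependence on time. There UCP holds with no regularity in $(x,v)$.

\begin{theorem}\label{thm2}
Let $d=1$. Let $b,c$ be complex measurable functions on $I\times X\times\R$ such that, for some $C$ and some $1<s<4/3$,
\begin{equation}\label{1.3}
\|\partial_t^jb\|_{L^\infty}+\|\partial_t^jc\|_{L^\infty}\le C^{j+1}(j!)^s\qquad(j\ge0).
\end{equation}
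If $u,\partial_vu\in L^2(I\times X\times\R)$ and $u$ satisfies \eqref{1.1}, then $u\equiv0$.
\end{theorem}

\begin{corollary}\label{cor}
Consider in $L^2(\R^{2d})$ the control system
$$
(\partial_t+v\cdot\nabla_x-\Delta_v+\kappa|v|^2+b(x)\cdot\nabla_v+c(x,v))f=1_\omega h
$$
with real bounded measurable $b,c$. If $d=1$, it is approximately controllable from every nonempty open set $\omega$ in every positive time. If $d\ge2$, $b=0$ and $0\notin\overline\omega$, there are $c\in C_0^\infty(\R^{2d})$, arbitrarily small in $C^\infty$, for which it is neither approximately nor null controllable in any time.
\end{corollary}

We do not know whether the exponent $4/3$ is optimal. We also do not treat the narrower class of coefficients depending on $x$ alone when $d\ge2$.

The paper proceeds as follows. In Section 2 we choose the weight, study the symbol of the conjugated operator and construct approximate solutions. Section 3 contains a solvability result based on a subelliptic estimate, and Theorem \ref{thm1} is proved in Section 4. Two Carleman estimates for $d=1$ are derived in Section 5. The last section gives the proofs of Theorem \ref{thm2} and Corollary \ref{cor}.

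\section{Weight function and principal symbol}\label{sec2}

The two cases of Theorem \ref{thm1} are treated together. Put $y=x$, $\nu=F$ in case (i), and $y=(t,x)$, $\nu=(1,F)$ in case (ii). Write $z=(y,v)$, let $n$ be the number of these variables, and set
$$
Y=\nu\cdot\nabla_y,\qquad P_0=Y-\sum a_{il}\partial_{v_i}\partial_{v_l},\qquad P=P_0+b\cdot\nabla_v+c .
$$
In Sections 2--4, $\mu$ is large. All constants, including those implicit in $\lesssim$, $\simeq$ and $O(\cdot)$, are independent of $\mu$ and of the point considered.

By \eqref{1.2} and the pole shifting theorem \cite[Chapter 5]{So}, there is a real matrix $K$ such that the eigenvalues of $A+BK$ have positive real parts. Lyapunov's equation gives a symmetric positive definite $H$ with $Hx\cdot(A+BK)x=|x|^2$. Let
$$
\ell=|v-Kx|,\qquad \rho=\ep^2-Hx\cdot x-\ell^4,\qquad \Omega=\{z:\rho>0\}.
$$
Since $F(0)=0$, the iterated brackets of $Y$ with the $\partial_{v_i}$ have as $x$-components at the origin the columns of $\pm B,\pm AB,\dots$. We can therefore fix $\ep>0$ so small that the following hold on $\overline\Omega$: $(x,v)\in\mathcal O$; the fields $Y,\partial_{v_1},\dots,\partial_{v_d}$ satisfy H\"ormander's bracket condition; $\operatorname{rank}\partial_vF\ge\operatorname{rank}B$; and $Hx\cdot F(x,Kx)\ge|x|^2/2$. The last property gives
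\begin{equation}\label{2.1}
-Y\rho>0\quad\text{on the compact set }\{\rho=\ell=0\}.
\end{equation}

We take $\Phi=-\rho^{-5}$, so that $\nabla\Phi=\tau\nabla\rho$ with $\tau=5\rho^{-6}$. The conjugated operator is
\begin{equation}\label{2.2}
P_\Phi:=e^{-\Phi}(P-\mu)e^{\Phi}=P_0+g\cdot\nabla_v-k^2,
\end{equation}
where $g=b-2a\nabla_v\Phi$ and
$$
k^2=\mu-\tau Y\rho+a\nabla_v\Phi\cdot\nabla_v\Phi+\operatorname{tr}(a\nabla_v^2\Phi)-b\cdot\nabla_v\Phi-c .
$$
We have $|\nabla_v\Phi|=4\tau\ell^3$ and $|\nabla_v^2\Phi|\lesssim\tau\ell^2+\tau^{7/6}\ell^6$. Hence the last three terms are $O((\tau+\tau^2\ell^6)^{2/3})$. Near $\{\rho=\ell=0\}$ we use \eqref{2.1}, and near the rest of $\partial\Omega$ the term $\tau^2\ell^6$ dominates $\tau$. Away from $\partial\Omega$ the term $\mu$ dominates. Consequently
\begin{equation}\label{2.3}
k^2\simeq\mu+\tau+\tau^2\ell^6\quad\text{in }\Omega ,
\end{equation}
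and we let $k$ be the positive square root. It follows that $\rho^{-1}\lesssim k^{1/3}$, and that $\tau\ell^{3-i}=(\tau\ell^3)^{1-i/3}\tau^{i/3}\lesssim k^{1+i/3}$ for $0\le i\le3$. Now $\nabla_v\Phi$ is $\tau$ times a homogeneous cubic polynomial in $v-Kx$, and $|\partial^\alpha\tau|\le C_\alpha\tau\rho^{-|\alpha|}$. So the Leibniz rule yields
\begin{equation}\label{2.4}
|\partial^\alpha\nabla_v\Phi|+|\partial^\alpha g|+|\partial^\alpha k|\le C_\alpha k^{1+|\alpha|/3}.
\end{equation}
Let $\B_z$ be the ball with center $z$ and radius $k(z)^{-1/2}$. Since $\operatorname{dist}(z,\partial\Omega)\gtrsim\rho\gtrsim k^{-1/3}$, we have $\B_z\Subset\Omega$. By \eqref{2.4}, $k\simeq k(z)$ on $\B_z$. Finally we put $Q=e^{-\Phi}\nabla_v^je^\Phi$.

\begin{lemma}\label{lem2}
For every $z_0\in\Omega$ there is a real $w_{z_0}\in C_0^\infty(\B_{z_0})$ such that, with $k_0=k(z_0)$ and for all $\alpha,N$,
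\begin{equation}\label{2.5}
|Qw_{z_0}(z_0)|\ge1,\quad |\partial^\alpha w_{z_0}|\le C_\alpha k_0^{3|\alpha|},\quad |\partial^\alpha P_\Phi w_{z_0}|\le C_{\alpha,N}k_0^{-N}.
\end{equation}
\end{lemma}

\pf Put $h=k_0^{-1/2}$, $a_0=a(z_0)$, $\nu_0=\nu(z_0)$ and $J=\partial_v\nu(z_0)$. Let $R$ be the symmetric matrix which multiplies $\nu_0$ by $\max(1,|\nu_0|/h)$ and is the identity on $\nu_0^\perp$. We introduce $Z=(\tilde y,\tilde v)$ by
$$
y=y_0+h^4R\tilde y,\qquad v=v_0+h\tilde v .
$$
Note that $\|h^4R\|\lesssim h^3$ and $\|R^{-1}\|\le1$. We have $h^4P_\Phi=p(Z,hD_Z)$, where for $\zeta=(\xi,\eta)$
$$
p(Z,\zeta)=a\eta\cdot\eta-k^2/k_0^2+i\big(h^{-1}R^{-1}\nu\cdot\xi+k_0^{-1}g\cdot\eta\big).
$$
By \eqref{2.4}, the coefficients of $p$ differ by $O(h^{1/3})$ in $C^\infty(|Z|<1)$ from those of
$$
p_0=a_0\eta\cdot\eta-1+i\big((\beta+R^{-1}J\tilde v)\cdot\xi+\gamma\cdot\eta\big),
$$
and they agree at $Z=0$. Here $\beta=h^{-1}R^{-1}\nu_0$ has length at most $1$, and $\gamma=g(z_0)/k_0$ is bounded. With the convention $\{f_1,f_2\}=\partial_\zeta f_1\cdot\partial_Zf_2-\partial_Zf_1\cdot\partial_\zeta f_2$,
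$$
\{\Re p_0,\Im p_0\}=2R^{-1}Ja_0\eta\cdot\xi .
$$
We claim that there is a real $\zeta_0=(\xi,\eta)=O(1)$ with
\begin{equation}\label{2.6}
p(0,\zeta_0)=0,\qquad -\{\Re p,\Im p\}(0,\zeta_0)\gtrsim1 .
\end{equation}
It suffices to check this for $p_0$.

Suppose first that $|\nu_0|\ge h$, so that $|\beta|=1$. There is a unit vector $e\perp\nu_0$ with $|J^Te|\gtrsim1$. In case (i) this holds because the second singular value of $J$ is bounded below. In case (ii) we normalize $(-F(z_0)\cdot e',e')$, where $e'$ is a unit vector with $|\partial_vF(z_0)^Te'|\gtrsim1$. Let $\eta$ be the negative multiple of $J^Te$ with $a_0\eta\cdot\eta=1$, and let $\xi=\lambda e-(\gamma\cdot\eta)\beta$. Then $p_0(0,\zeta_0)=0$, and the bracket equals $-2\lambda(a_0J^Te\cdot J^Te)^{1/2}+O(1)$. A large fixed $\lambda$ gives \eqref{2.6}.

If $|\nu_0|<h$, we are in case (i) and $R$ is the identity. There is a two-dimensional space of vectors $\eta$ on which $|Ja_0\eta|\gtrsim|\eta|$. In it we choose $\eta$ with $a_0\eta\cdot\eta=1$ and $\gamma\cdot\eta=\beta\cdot Ja_0\eta$, and we set $\xi=-Ja_0\eta$. Then $p_0(0,\zeta_0)=0$ and the bracket is $-2|Ja_0\eta|^2$. This proves the claim.

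We now recall H\"ormander's construction, to see that it is uniform. At $(0,\zeta_0)$, \eqref{2.6} says that $\Im(-\partial_Zp\cdot\overline{\partial_\zeta p})\gtrsim1$. Hence $|\partial_\zeta p|\gtrsim1$, and by \cite[Section 6.1]{H63} there is a complex symmetric matrix $M$ with $\Im M>0$ and $M\partial_\zeta p=-\partial_Zp$. The two vectors range over a compact set on which this inequality holds, and $M$ can be adjusted continuously under small changes of them. So we may take $\|M\|\lesssim1$ and $\Im M\gtrsim1$. For a phase $\phi$ and an amplitude $\mathsf a$,
$$
e^{-i\phi/h}p(Z,hD)(e^{i\phi/h}\mathsf a)=p(Z,\nabla\phi)\mathsf a+hT_1\mathsf a+h^2T_2\mathsf a,
$$
where $T_2$ has order two and $T_1$ is $\partial_\zeta p(Z,\nabla\phi)\cdot D$ plus a function. The operator $\partial_\zeta p(0,\zeta_0)\cdot D$ maps homogeneous polynomials of degree $l+1$ onto those of degree $l$, with a right inverse bounded in terms of $l$. Starting from $\phi=\zeta_0\cdot Z+\frac12MZ\cdot Z+\cdots$, we can thus solve degree by degree, in formal power series,
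$$
p(Z,\nabla\phi)=0,\qquad T_1\mathsf a_0=0,\qquad T_1\mathsf a_l=-T_2\mathsf a_{l-1},
$$
with $\mathsf a_0(0)=1$ and $\mathsf a_l(0)=0$ for $l\ge1$. Each Taylor coefficient is uniformly bounded. Borel summation in $(Z,h)$ and a fixed cutoff give $\phi$ and $\mathsf a\sim\sum h^l\mathsf a_l$, bounded in $C^\infty$, with $\Im\phi\gtrsim|Z|^2$ on $\operatorname{supp}\mathsf a\subset\{|Z|<1/2\}$. There $|Z|^{2N}|e^{i\phi/h}|=O(h^N)$, so $w=e^{i\phi/h}\mathsf a$ satisfies $p(Z,hD)w=O(h^\infty)$ in $C^\infty$.

In the variables $z$, each derivative of $w$ costs at most $Ch^{-5}\le Ck_0^3$. Moreover
$$
Qw(z_0)=(\nabla_v\Phi(z_0)+ik_0\eta)^{\otimes j}+O(k_0^{j-1/2}),
$$
and this has norm $\gtrsim k_0^j$. Since $P_\Phi$ and $Q$ are real, a fixed multiple of $\Re w$ or of $\Im w$ satisfies \eqref{2.5}.
\eproof

\section{Subelliptic estimates}\label{sec3}

Here we show that $P_\Phi$ becomes solvable, with rapid decay at $\partial\Omega$, when a large potential is added on a sufficiently dense set. We use H\"ormander's theorem (\cite{H67}, \cite[Section 22.2]{H3}) in the following form. Under the bracket condition, $P_0$ and its perturbations by smooth real terms $b'\cdot\nabla_v+c'$ are hypoelliptic. Also, there is $s\in(0,1/2]$ such that for all $l\ge0$
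\begin{equation}\label{3.1}
\|\phi\|_{H^{l+s}}+\|\nabla_v\phi\|_{H^{l+s}}\le C_l\big(\|P_0\phi\|_{H^l}+\|\phi\|_{H^l}\big),\qquad\phi\in C_0^\infty(\Omega).
\end{equation}
The same is true for $P_0^*$.

Put $\delta=k^{-4/s}\le k^{-8}$. By \eqref{2.4} this function is slowly varying. So there are points $z_i$ such that the balls $D_i$ with centers $z_i$ and radii $\delta_i=\delta(z_i)$ form a locally finite covering of $\Omega$ with bounded overlap. In particular
\begin{equation}\label{3.2}
\sum_i\delta_i^n\lesssim1 .
\end{equation}
A smooth function on $\Omega$, depending on $\mu$, is called \emph{tempered} if each of its derivatives is $O(k^N)$ for some $N$. It is called \emph{negligible} if each of its derivatives is $O(k^{-N})$ for every $N$. Derivatives of order zero are included.

\begin{lemma}\label{lem3}
Let $\theta$ be tempered, with $0\le\theta\le1$ and $|D_i\cap\{\theta=1\}|\gtrsim|D_i|$ for all $i$. Let $f$ be real and negligible. Then for large $\mu$ the equation $(P_\Phi+k^4\theta)\psi=f$ has a real negligible solution $\psi$.
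\end{lemma}

\pf Let $\mathcal P$ be $P_\Phi+k^4\theta$ or its formal adjoint. Thus $\mathcal P$ is $P_0$ or $P_0^*$ plus $O(k)\cdot\nabla_v+O(k^2)+k^4\theta$. We first prove that for $z\in\Omega$, $k_0=k(z)$ and real $\phi\in C^\infty(\Omega)$,
\begin{equation}\label{3.3}
\|\phi\|_{L^2(\frac12\B_z)}\lesssim k_0^{-2}E,\qquad E:=k_0\|\phi\|_{L^2(\B_z)}+\|\mathcal P\phi\|_{L^2(\B_z)} .
\end{equation}
Take $\chi,\tilde\chi\in C_0^\infty(\B_z)$ with $\chi=1$ on $\frac12\B_z$, $\tilde\chi=1$ on $\operatorname{supp}\chi$, and derivatives of order $l$ of size $O(k_0^{l/2})$. Integration by parts in $(\mathcal P\phi,\tilde\chi^2\phi)$ gives
\begin{equation}\label{3.4}
\|\tilde\chi\nabla_v\phi\|+k_0^2\|\tilde\chi\theta^{1/2}\phi\|\lesssim E .
\end{equation}
Hence $\|P_0(\chi\phi)\|$, or $\|P_0^*(\chi\phi)\|$ in the adjoint case, is $O(k_0^2E)$. By \eqref{3.1}, $\|\chi\phi\|_{H^s}\lesssim k_0^2E$.

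For any function $\varphi$, we average $|\varphi(z')|^2\le2|\varphi(z')-\varphi(z'')|^2+2|\varphi(z'')|^2$ over $z''\in D_i\cap\{\theta=1\}$ and integrate over $z'\in D_i$. This gives
$$
\int_{D_i}|\varphi|^2\lesssim\delta_i^{2s}\iint_{D_i\times D_i}\frac{|\varphi(z')-\varphi(z'')|^2}{|z'-z''|^{n+2s}}\,dz'dz''+\int_{D_i}\theta|\varphi|^2 .
$$
We take $\varphi=\chi\phi$ and sum over the balls which meet $\B_z$. For these balls $\delta_i^s\simeq k_0^{-4}$, so
$$
\|\chi\phi\|\lesssim k_0^{-4}\|\chi\phi\|_{H^s}+\|\theta^{1/2}\chi\phi\|\lesssim k_0^{-2}E .
$$
This is \eqref{3.3}.

Now sum the squares of \eqref{3.3} over a covering of $\Omega$ by balls $\frac12\B_z$ for which the $\B_z$ have bounded overlap. Since $k\gtrsim\mu^{1/2}$, we get $\|\phi\|\lesssim\|(P_\Phi+k^4\theta)^*\phi\|$ on $C_0^\infty(\Omega)$ for large $\mu$. The Hahn--Banach theorem provides a real solution $\psi\in L^2(\Omega)$ with $\|\psi\|\lesssim\|f\|\lesssim1$. It is smooth by hypoellipticity.

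Suppose that $\|\psi\|_{L^2(\B_z)}\le C_Nk(z)^{-N}$ for all $z$, as is true for $N=0$. By \eqref{3.3} the same bound holds on $\frac12\B_z$ with $N+1$ in place of $N$. It then holds on $\B_z$, which is covered by a bounded number of half balls with centers in $\B_z$. So it holds for every $N$. By \eqref{3.4} it also holds for $\nabla_v\psi$. Finally, since the coefficients are tempered, any two nested cutoffs at the scale of $\B_z$ satisfy
$$
\|P_0(\chi\psi)\|_{H^l}\le\|\chi f\|_{H^l}+C_lk_0^{N_l}\big(\|\tilde\chi\psi\|_{H^l}+\|\nabla_v(\tilde\chi\psi)\|_{H^l}\big).
$$
Using \eqref{3.1} with $l=0,s,2s,\dots$, we find that every Sobolev norm of $\psi$ on $\frac12\B_z$ is $O(k_0^{-N})$ for all $N$. The Sobolev embedding shows that $\psi$ is negligible.
\eproof

\section{Proof of Theorem \ref{thm1}}\label{sec4}

With the points $z_i$ of Section 3 and numbers $\lambda_i\in[-1,1]$, we form the locally finite sum
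$$
w=\sum_i\lambda_iw_{z_i},\qquad G=Qw .
$$
By \eqref{3.2}, at most $C\delta(z)^{-n}$ of the balls $\B_{z_i}$ contain a given point $z$. So \eqref{2.4} and \eqref{2.5} show that $w$ is tempered, that $P_\Phi w$ is negligible, and that
\begin{equation}\label{4.1}
|\partial^\alpha G|\le C_\alpha\delta^{-n}k^{3|\alpha|+6}\le C_\alpha\delta^{-n-1-|\alpha|/2}.
\end{equation}
These bounds are uniform in the $\lambda_i$.

Choose the $\lambda_i$ independently and uniformly at random. Since $|Qw_{z_i}(z_i)|\ge1$, conditioning on the other coefficients shows that the event $|G(z_i)|\le c_0\delta_i^n$ has probability at most $c_0\delta_i^n$. By \eqref{3.2}, these probabilities add up to less than one for a small constant $c_0$. We fix a choice for which $|G(z_i)|>c_0\delta_i^n$ for all $i$.

Let $\Pi_i$ be the Taylor polynomial of $G$ at $z_i$ of degree $4n+3$. By \eqref{4.1}, $G-\Pi_i=O(\delta_i^{n+1})$ on $D_i$. Equivalence of norms on polynomials gives $|\nabla\Pi_i|\lesssim\delta_i^{-1}\sup_{D_i}|\Pi_i|$ on $D_i$. Hence $|\Pi_i|\ge\frac12\sup_{D_i}|\Pi_i|\ge\frac12c_0\delta_i^n$ on a fixed proportion of $D_i$. For large $\mu$ we conclude that
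\begin{equation}\label{4.2}
|D_i\cap\{|G|\ge2\delta^{n+1}\}|\gtrsim|D_i| .
\end{equation}

Let $\Theta$ be a smooth function with values in $[0,1]$, equal to $0$ on the unit ball and to $1$ outside the ball of radius $2$. By \eqref{4.2}, Lemma \ref{lem3} applies to $\theta=\Theta(\delta^{-n-1}G)$ and $f=P_\Phi w$. With the resulting $\psi$ we define
$$
u=e^\Phi(w-\psi),\qquad \tilde G=e^{-\Phi}\nabla_v^ju=G-Q\psi .
$$
Then $(P-\mu)u=e^\Phi k^4\theta\psi$. Since $Q\psi$ is negligible, for large $\mu$ we have $|\tilde G|\ge\frac12\delta^{n+1}$ on the support of $\theta$ in $\Omega$. In particular $u\not\equiv0$. The function
$$
q=-k^4\theta\psi\,\tilde G/|\tilde G|^2,
$$
taken to be zero off that support, is real, smooth and negligible. It satisfies $(P-\mu)u+q\cdot\nabla_v^ju=0$ in $\Omega$.

By \eqref{2.3}, $\mu^{1/2}+\rho^{-3}\lesssim k\lesssim\mu^{1/2}+\rho^{-6}$. The lower bound shows that $q$ vanishes to infinite order at $\partial\Omega$, and that $\|q\|_{C^N}=O(\mu^{-N})$. The upper bound shows that $u$, which is $e^{-\rho^{-5}}$ times a tempered function, also vanishes to infinite order there. Extending $u$ and $q$ by zero finishes the proof.
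\eproof

\section{Carleman estimates}\label{sec5}

From now on $d=1$, and the notation of Sections 2--4 is no longer in force. Functions in this section take values in a separable Hilbert space with norm $|\cdot|$. The first estimate will move zeros in the $v$-direction, including across $v=0$.

\begin{lemma}\label{lem51}
Let $\Sigma\subset\{(x,v):v\ge0\}$ be compact and $\varphi=\phi(v)-M(x-x_0)^2$. Assume either that $\phi'=-1$, or that $\phi'$ is a positive multiple of $v^2$ and $\Sigma\subset\{v>0\}$. Let $f$ be supported in $\Sigma$, with $f$, $f_v$ and $h=(v\partial_x-\partial_v^2)f$ in $L^2(\R^2)$. Then
\begin{equation}\label{5.1}
\|v^{-1}f\|+\|v^{-1}f_v\|\le C\|h\|,
\end{equation}
and for $\tau\ge\tau_0$
\begin{equation}\label{5.2}
\tau^3\|v^{-1}e^{\tau\varphi}f\|^2+\tau\|v^{-1}e^{\tau\varphi}f_v\|^2\le C\|v^{-1/2}e^{\tau\varphi}h\|^2 .
\end{equation}
Here $C$ and $\tau_0$ depend only on $\Sigma$ and $\varphi$.
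\end{lemma}

\pf Take the Fourier transform in $x$ and fix the dual variable $\xi$. In $L^2(\R_v)$ we have $\|\hat f_v\|^2\le\|\hat h\|\|\hat f\|$ and $\|\hat f\|^2\le2\|\hat f_v\|\|v\hat f\|$. Their product gives $\|\hat f_v\|\|\hat f\|\le2\|\hat h\|\|v\hat f\|$. Therefore
$$
\|\hat h\|^2\ge\|\hat f_{vv}\|^2+\xi^2\|v\hat f\|^2-2|\xi|\|\hat f_v\|\|\hat f\|\ge\|\hat f_{vv}\|^2-4\|\hat h\|^2 .
$$
As $f=0$ for $v<0$, Hardy's inequality gives \eqref{5.1}.

For \eqref{5.2} we may assume that the right side is finite. Mollification in $x$ commutes with the operator and with powers of $v$, so we may also assume that $f$ is smooth in $x$. Then $w=e^{\tau\varphi}f$ satisfies $v^{-1/2}w_{vv}\in L^2$. As $v\downarrow0$ we have $w_v=o(v^{1/2})$ and $w=o(v^{3/2})$ in $L^2_x$. Write
$$
-e^{\tau\varphi}h=(w_{vv}+\tau^2\phi'^2w)+(-2\tau\phi'w_v-vw_x)+O(\tau)w .
$$
Twice the real inner product of the two brackets in $L^2(v^{-1}dxdv)$ equals
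$$
2\tau\int(\phi'/v)'|w_v|^2+2\tau^3\int(\phi'^3/v)'|w|^2,
$$
because the terms with $w_x$ integrate to zero and the boundary terms vanish. Under either assumption, $(\phi'/v)'\gtrsim v^{-2}$ and $(\phi'^3/v)'\gtrsim v^{-2}$ on $\Sigma$. The term $O(\tau)w$ is absorbed for large $\tau$, and \eqref{5.2} follows.
\eproof

The second estimate will move zeros in the $x$-direction. For $v<0$ we use the variable $r=\frac23|v|^{3/2}$. Then
\begin{equation}\label{5.3}
\partial_t+v\partial_x-\partial_v^2+\kappa v^2=v\Big(\mathcal H+\frac1{3r}\partial_r\Big),\qquad \mathcal H=Y+\partial_r^2-W,
\end{equation}
where $Y=\partial_x+m(r)\partial_t$, $m=1/v$ and $W=\kappa|v|\ge0$. For $r\ge1$ we have $|m|\le r^{-2/3}$, $|m'|\le r^{-5/3}$ and $|W'|\le\kappa$.

Fix a smooth nondecreasing function $g_0$ on $(0,\infty)$, equal to $r^{3/2}$ for $r\le1$ and constant for $r\ge2$. For $0<\ep\le1/4$, $0<T\le1$ and $\tau\ge1$, we set
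$$
\sigma=\ep-x-\ep t^2/T^2,\qquad D=\{|\sigma|<2\ep,\ |t|<2T,\ r>T^{-3/2}\},
$$
$$
g(r)=\tau^4g_0(r/\tau^2),\qquad \Psi=\sigma_+^3g(r),\qquad \Phi=\Psi+\sigma^2/\ep,
$$
$$
\Lambda=\ep^{-1}(1+\Psi)+\Psi^3r^{-4}.
$$
For fixed $\tau$ the weight $\Phi$ is bounded on $D$, and $\Psi\le\Phi\le\Psi+1$ there.

\begin{lemma}\label{lem52}
There are $\ep_0,C>0$, depending only on $\kappa$, with the following property. Let $\ep\le\ep_0$. Let $f$ be supported in $D$ at a positive distance from $\partial D$, with $f,f_r,f_t,\mathcal Hf\in L^2(dtdxdr)$. Then
\begin{equation}\label{5.4}
\int e^{2\Phi}\big(\ep^{-1/2}|f_r|^2+\Lambda|f|^2\big)\le C\int e^{2\Phi}\Big(|\mathcal Hf|^2+\frac{\ep^{2/3}\Lambda}{(1+\Psi)^{8/3}}|f_t|^2\Big).
\end{equation}
\end{lemma}

\pf The constants below do not depend on $\ep,T,\tau$. Cutting off at large $r$ and mollifying in $(t,x)$, which commutes with $\mathcal H$, we reduce to $f\in H^2$ with compact support. Put $w=e^\Phi f$. Then $e^\Phi\mathcal Hf=Sw+Aw$, where
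$$
S=\partial_r^2+G,\qquad G=\Phi_r^2-Y\Phi-W,\qquad A=Y-2\Phi_r\partial_r-\Phi_{rr}.
$$
Integration by parts gives
\begin{equation}\label{5.5}
\begin{aligned}
2\Re(Sw,Aw)=\int\Big(&4\Phi_{rr}|w_r|^2-2m'\Re\langle w_r,w_t\rangle\\
&+(2\Phi_rG_r-YG-\Phi_{rrrr})|w|^2\Big).
\end{aligned}
\end{equation}
Write $\theta(\sigma)=\sigma_+^3$, $\Phi_\sigma=\theta'g+2\sigma/\ep$ and $\zeta=-Y\sigma=1-m\sigma_t$. Since $r^{-2/3}\le T$ and $|\sigma_t|\le4\ep/T$ in $D$,
\begin{equation}\label{5.6}
|\zeta-1|+|Y\zeta|+r|\zeta_r|+r^{-2/3}|\sigma_t|\lesssim\ep .
\end{equation}
From $Y\Phi=-\zeta\Phi_\sigma$ and $\Phi_r=\theta g'$ we compute
\begin{equation}\label{5.7}
\begin{aligned}
2\Phi_rG_r-YG={}&4\Phi_r^2\Phi_{rr}+4\zeta\theta\theta'g'^2+\zeta^2(\theta''g+2/\ep)\\
&+(2\zeta_r\Phi_r-Y\zeta)\Phi_\sigma-2\Phi_rW'.
\end{aligned}
\end{equation}

Let $\Gamma=\theta\theta'g'^2+\theta''g+1/\ep$. In $D$ we have $\theta\le\ep\theta'$ and $\theta'\le\ep\theta''$. For $r\le\tau^2$ we have $g=\tau r^{3/2}$. For $r\ge\tau^2$ we have $g\lesssim r^2$, $0\le g'\lesssim r$ and $|g''|+|g''''|\lesssim1$. Checking the two ranges separately, we get
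\begin{equation}\label{5.8}
\begin{gathered}
1+\Psi+\Phi_r^2+|\Phi_\sigma|+|\Phi_{rrrr}|\lesssim\ep\Gamma,\qquad r^{-1}\Phi_r|\Phi_\sigma|\lesssim\Gamma,\\
\Phi_{rr}\ge\tfrac34\Psi r^{-2}-C,\qquad \Phi_r^2\Phi_{rr}\ge\Psi^3r^{-4}-C\ep\Gamma .
\end{gathered}
\end{equation}
By \eqref{5.6} and \eqref{5.8}, the second line of \eqref{5.7} is $O(\ep\Gamma)$. So for small $\ep$ the coefficient of $|w|^2$ in \eqref{5.5} is at least $\frac12\Gamma+\Psi^3r^{-4}$. Also $G\le C\ep\Gamma$, because $W\ge0$. Hence
$$
\|w_r\|^2=\int G|w|^2-\Re(Sw,w)\lesssim\ep^{1/2}\Big(\|Sw\|^2+\int\Gamma|w|^2\Big).
$$
We combine these facts with $\|Sw+Aw\|^2\ge\|Sw\|^2+2\Re(Sw,Aw)$. With $p=\ep^{-1/2}+\Psi r^{-2}$ we obtain, for small $\ep$,
\begin{equation}\label{5.9}
\int\big(p|w_r|^2+(\Gamma+\Lambda)|w|^2\big)\lesssim\|e^\Phi\mathcal Hf\|^2+\int r^{-5/3}|w_r||w_t| .
\end{equation}
By Young's inequality the last integral may be replaced by $\int r^{-10/3}p^{-1}|w_t|^2$.

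Now $w_t=e^\Phi f_t+\sigma_t\Phi_\sigma w$. Since $\theta'^2=\frac32\theta\theta''$, \eqref{5.6} gives
$$
r^{-10/3}\sigma_t^2\Phi_\sigma^2\lesssim\ep^2r^{-2}(\Psi\theta''g+1)\lesssim\ep^2p\,\Gamma ,
$$
so the second part of $w_t$ is absorbed. For the first part we use
$$
p\Lambda\gtrsim\ep^{-3/2}(1+\Psi)+(1+\Psi)^4r^{-6}\ge\ep^{-2/3}(1+\Psi)^{8/3}r^{-10/3},
$$
where the last step takes the geometric mean with weights $4/9$ and $5/9$. This produces the right side of \eqref{5.4}. The left side is controlled by that of \eqref{5.9}, because $e^{2\Phi}|f_r|^2\lesssim|w_r|^2+\ep\Gamma|w|^2$.
\eproof

\section{Proof of Theorem \ref{thm2}}\label{sec6}

We first replace $u$ by a vector valued function whose time derivative can be absorbed in the two Carleman estimates. Then we apply these estimates in turn.

\medskip\noindent\emph{Step 1. Control of the time derivative.}
Let $\mathcal G$ be the completion of $L^2(\R_{t'})$ for the norm $\|f\|_{\mathcal G}=\|e^{-|\lambda|^{3/4}}\hat f(\lambda)\|_{L^2}$. Splitting the frequencies at $|\lambda|^{3/4}=2N$ gives
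\begin{equation}\label{6.1}
\|\partial_{t'}f\|_{\mathcal G}\lesssim N^{4/3}\|f\|_{\mathcal G}+e^{-N}\|f\|_{L^2}\qquad(N\ge1).
\end{equation}
A compactly supported function of Gevrey order $s$ has Fourier transform $O(e^{-c_0|\lambda|^{1/s}})$ for some $c_0>0$. Since $1/s>3/4$ and $|\lambda|^{3/4}$ is subadditive, Young's convolution inequality shows that it is a bounded multiplier on $\mathcal G$. The bound depends only on its support and its Gevrey constants.

Let $I'\Subset I$ be an open interval, and choose $\delta>0$ with $I'+[-2\delta,2\delta]\subset I$. Take $\psi$ of Gevrey order $s$, positive on $(-\delta,\delta)$ and zero elsewhere. On $I'\times X\times\R$ we define $U=(U_j)_{j\ge0}$, with values in $\ell^2(\mathcal G)$, and a scalar function $u^*$ by
$$
U_j(t,x,v)(t')=(j!)^{-4/3}\psi^{(j)}(t')\,u(t+t',x,v),
$$
$$
u^*(t,x,v)=\|u(\cdot,x,v)\|_{L^2(t-\delta,t+\delta)} .
$$
We have $\|U_j\|_{L^2_{t'}}\le C^{j+1}(j!)^{s-4/3}u^*$. The functions $U,U_v,u^*,\partial_vu^*$ are in $L^2$, and $U$ and $u^*$ vanish at the same points. By \eqref{1.3} we may apply the multiplier property to $b(t+t',x,v)$ and $c(t+t',x,v)$, cut off in $t'$ by a Gevrey function which is $1$ on $[-\delta,\delta]$ and supported in $(-2\delta,2\delta)$. This gives
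\begin{equation}\label{6.2}
|(\partial_t+v\partial_x-\partial_v^2+\kappa v^2)U|\lesssim|U|+|U_v| .
\end{equation}
Next, $\partial_tU_j=\partial_{t'}U_j-(j+1)^{4/3}U_{j+1}$. We estimate the first term by \eqref{6.1}. In the second, the indices with $j+1\le N$ contribute at most $N^{4/3}|U|$. The others contribute $O(e^{-N}u^*)$, since $\sum_je^jj^{4/3}C^j(j!)^{s-4/3}<\infty$. Thus, at almost every point,
\begin{equation}\label{6.3}
|U_t|\lesssim N^{4/3}|U|+e^{-N}u^*\qquad\text{for all }N\ge1 .
\end{equation}
We know that $U=0$ on $I'\times\omega$. As $I'$ is arbitrary, it suffices to show that $U\equiv0$. Note that \eqref{6.2} and \eqref{6.3} are invariant under the reflection $(x,v)\mapsto(-x,-v)$.

\medskip\noindent\emph{Step 2. Propagation in $v$.}
Suppose that $U=0$ on $I''\times J\times(v_1,v_2)$, where $I''\subset I'$ and $J\subset X$ are open intervals and $v_1<v_2$. We show that $U=0$ on $I''\times J\times\R$. Let $x_0\in J$, and consider a velocity $v_*$ in one of the following situations.

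(a) $v_*\ge v_2\ge0$. We redefine $U$ and $u^*$ to be zero for $v<v_2$, and take $\phi=v_*+1-v$.

(b) $0<v_*\le v_1$. We redefine $U$ and $u^*$ to be zero for $v>v_1$, and take $\phi=4(v/v_*)^3-2$.

\noindent
These changes preserve \eqref{6.2} and \eqref{6.3} on $I''\times J\times\R$. Let $\varphi=\phi-M(x-x_0)^2$ and $f=\chi(\varphi)U$, where $\chi$ is smooth, equal to $1$ on $[0,\infty)$ and to $0$ on $(-\infty,-1]$. For large $M$, the support of $f$ in $(x,v)$ lies in a compact set $\Sigma\subset J\times\R$ as in Lemma \ref{lem51}. By \eqref{5.1} with a larger cutoff, and by Hardy's inequality for $u^*$, the functions $U/v$, $U_v/v$ and $u^*/v$ are in $L^2(I''\times\Sigma)$.

Taking for $N$ a large constant multiple of $\tau$ in \eqref{6.3}, we have on this set
$$
e^{\tau\varphi}|U_t|\lesssim\tau^{4/3}e^{\tau\varphi}|U|+u^* .
$$
We apply \eqref{5.2} for almost every $t$ and integrate over $I''$. The derivatives of the cutoff are supported where $\varphi\le0$. So
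\begin{multline*}
\tau^3\|v^{-1}e^{\tau\varphi}f\|^2+\tau\|v^{-1}e^{\tau\varphi}f_v\|^2\\
\le C\big(\tau^{8/3}\|v^{-1}e^{\tau\varphi}f\|^2+\|v^{-1}e^{\tau\varphi}f_v\|^2+1\big),
\end{multline*}
with $C$ independent of $\tau$. Letting $\tau\to\infty$, we find that $U=0$ where $\varphi>0$, and in particular near $(x_0,v_*)$.

After shrinking $(v_1,v_2)$ and reflecting, we may assume that $v_1>0$. Then (a) and (b) show that the original $U$ vanishes on $I''\times J\times(0,\infty)$. A reflection and (a) with $v_2=0$ give the remaining velocities.

\medskip\noindent\emph{Step 3. Propagation in $x$.}
By Step 2 there is a nonempty maximal interval $(x_1,x_2)\subset X$ such that $U=0$ on $I'\times(x_1,x_2)\times\R$. Suppose that it is not all of $X$. After a reflection and a translation, $x_2=0\in X$. We redefine $U$ and $u^*$ to be zero for $x<0$. Let $t_0\in I'$. We translate it to $0$ and choose $T\le1$ with $[-2T,2T]\subset I'$.

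In the region $v<0$, $r\ge1$, put $V=U/r$. Then $V,V_r,V_t$ and $u^*/r$ are in $L^2(dtdxdr)$. By \eqref{5.3} and \eqref{6.2},
\begin{equation}\label{6.4}
|\mathcal HV|\le C_1(|V|+|V_r|).
\end{equation}
In $D$ we use \eqref{6.3} with $N=1+\Psi\ge\Phi$, which gives
\begin{equation}\label{6.5}
e^\Phi|V_t|\le C_1\big((1+\Psi)^{4/3}e^\Phi|V|+u^*/r\big).
\end{equation}
The constant $C_1$ is independent of $t_0,T,\ep,\tau$.

Let $r_1=T^{-3/2}+2$ and $f=\chi(\sigma/\ep)\chi(r-r_1)V$, with $\chi$ as in Step 2. On the support of $f$ we have $0\le x\le2\ep$, $|\sigma|\le\ep$, $|t|\le\sqrt2\,T$ and $r\ge r_1-1$. So Lemma \ref{lem52} applies if $\ep\le\ep_0$ and $2\ep\in X$. We insert \eqref{6.4} and \eqref{6.5} in \eqref{5.4}. Since $\Lambda\ge1/\ep$, the terms in $f$ and $f_r$ are absorbed when $\ep$ is small in terms of $C_1$ and $\kappa$. We fix such an $\ep$. It does not depend on $t_0$ or $T$.

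Two kinds of terms remain. One contains $u^*/r$ and no exponential weight. The other contains derivatives of the cutoffs, and for $\tau^2\ge r_1$ it is supported where $\Phi\le1+\tau\ep^3r_1^{3/2}$. Moreover $\Lambda(1+\Psi)^{-8/3}\le C_\ep\tau^2$. Hence
$$
\int e^{2\Phi}|f|^2\le C\tau^2\exp\big(2\tau\ep^3r_1^{3/2}\big),
$$
with $C$ independent of $\tau$. For $r\le\tau^2$ we have $\Phi\ge\tau\sigma_+^3r^{3/2}$. Letting $\tau\to\infty$, we see that $U=0$ where $\sigma>\ep/2$ and $r>4r_1$. The condition on $\sigma$ holds for $|t|<T/2$ and $0<x<\ep/4$. By Step 2, $U=0$ for these $(t,x)$ and all $v$.

Since $\ep$ is the same for every $t_0\in I'$, $U$ vanishes on $I'\times(0,\ep/4)\times\R$. This contradicts the maximality of $(x_1,x_2)$, and Theorem \ref{thm2} is proved.
\eproof

\noindent{\bf Proof of Corollary \ref{cor}.}
By duality, approximate controllability in time $T$ means that a solution $u\in C([0,T];L^2)$ of the adjoint equation which vanishes on $(0,T)\times\omega$ is zero. The energy estimate gives $\nabla_vu\in L^2$. After reversing $t$ and $v$, the adjoint equation has the form \eqref{1.1}. So Theorem \ref{thm2} settles the case $d=1$.

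For $d\ge2$ we apply Theorem \ref{thm1}(i) with $j=0$ to $-v\cdot\nabla_x-\Delta_v+\kappa|v|^2$, in a neighborhood of the origin disjoint from $\omega$. We take $c=q$. Then for every control $h$ we have $(f(t),u)=e^{-\mu t}(f(0),u)$. This rules out both approximate and null controllability.
\eproof

\end{document}
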